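\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\renewcommand\P{\mathbb P}
\newcommand\E{\mathbb E}
\newcommand\G{\mathbb G}
\newcommand\HH{\mathbb H}
\newcommand\VV{\mathsf V}
\newcommand\EE{\mathsf E}
\newcommand\Var{\operatorname{Var}}
\newcommand\Cov{\operatorname{Cov}}
\newcommand\LSD{\operatorname{LSD}}

\title[A central limit theorem for Lipschitz height functions]{A Lee--Yang theorem and a central limit theorem\\for Lipschitz height functions}
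\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Delocalised height functions are expected to have Gaussian fluctuations.
This article proves that individual heights are asymptotically normal for every convex pair potential with bounded increments, at every slope and with arbitrary fixed boundary values.
The heights may be integer or real.
First, we extend Lammers's \emph{cluster boundary swap} from the honeycomb dimer model to this class.
Second, we deduce a Lee--Yang theorem: the moment generating function of a height has no zeros in a strip whose width does not depend on the size of the domain.
Finally, we show that a height of variance $\sigma^2$ is normal up to the optimal error $O(1/\sigma)$, and we prove a local limit theorem with the same error.
In particular, the central limit theorem holds for integer heights on $\Z^2$ at every interior slope outside $\Z^2$, at every temperature.
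\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
A random height function is called delocalised if the variance of its heights diverges with the size of the system.
Many two-dimensional models with hard constraints on the increments are known to be delocalised.
Examples are graph homomorphisms on the square lattice~\cite{CPST,DHLRR}, integer Lipschitz functions on the triangular and hexagonal lattices~\cite{GM,LCUBIC,GL}, and real Lipschitz functions~\cite{MP}.
Sheffield~\cite{SHEFFIELD} proved that an integer height function on $\Z^2$ with any shift-invariant convex potential is delocalised at each interior slope outside $\Z^2$.

All these models are expected to have Gaussian fluctuations.
This is one of the open problems in~\cite[Chapter~10]{SHEFFIELD}, where the predicted limit is the Gaussian free field.
The prediction has been confirmed in models which offer some additional structure.
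These include dimers~\cite{KENYON}, weakly interacting dimers~\cite{GMT}, and the discrete Gaussian model at high temperature~\cite{BPR}.
They also include real heights with a smooth, uniformly convex potential~\cite{NS,MILLER}, for which Wu~\cite{WU} proved a local limit theorem.
More recent results cover the six-vertex model in a range of parameters~\cite{DKLM}, uniform real Lipschitz functions on the triangular lattice~\cite{OPENAI}, and certain three-dimensional Ising interfaces~\cite{LL}.

We consider the prediction for individual heights.
\emph{Is a height, or a height difference, asymptotically normal whenever its variance diverges?}
To our knowledge this was open for general convex potentials with hard constraints, for instance for integer $K$-Lipschitz functions on $\Z^2$ at a generic slope.
The difficulty is that such a model has no exact solution, no small parameter, and no Helffer--Sj\"ostrand representation.
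We answer the question affirmatively for the entire class.

\subsection{Lipschitz height functions}
We study random functions $f$ on a finite graph, with values in $\Z$ or $\R$, whose density is proportional to
$\exp(-\sum_eV_e(\nabla_ef))$.
Each potential $V_e$ is convex, and it is infinite outside an interval of length $r$.
The potentials may vary from edge to edge, and they need not be symmetric or smooth.
The only assumption on the graph is that its cycles are generated by cycles of length at most $\ell$.
A domain in $\Z^d$ with connected complement and arbitrary boundary values has $\ell=4$.
All our estimates depend on the model through the product $\ell r$ only.

\subsection{The cluster swap and the cluster boundary swap}
Sheffield's \emph{cluster swap}~\cite{SHEFFIELD} exchanges two independent samples on a random set without changing their joint law.
Lammers~\cite{LAMMERS} found a sharper version for the honeycomb dimer model and its analogues in higher dimensions.
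There, the level sets of the difference of two samples are the vertices of a tree.
The edges of the tree are the boundaries between level sets, and they are oriented by independent fair coins.
He used this \emph{cluster boundary swap} to express covariances geometrically and to prove strict convexity of the surface tension.

This tree of coins is the idea on which the present article is built.
It is not directly available in other models, since distinct boundaries can meet at a face or on an edge, and then their orientations interact.
We recover it by using only the levels which are multiples of $\ell r$.
Two ingredients of the construction have precedents.
Reflections about a level, with auxiliary variables on the edges, appear in~\cite{EHMPS,SHEFFIELD,CAP}.
The encoding of a height by two interlaced labels resembles the two-spin representation in~\cite{GM}.

\subsection{Main results}
First, we construct the cluster boundary swap for all Lipschitz height functions.
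If $f$ and $f'$ are independent samples then, conditional on some data which includes $f+f'$, the difference $f-f'$ is a sum of functions bounded by $\ell r$ with independent fair signs (Theorem~\ref{thm:swap}).

Second, we prove a theorem of Lee--Yang type.
Let $X$ be a height, a height difference, or an average of such variables.
Then
\[
  \E e^{zX}\neq0\qquad\text{whenever}\qquad|\operatorname{Im}z|<\frac{\pi}{2\ell r}
\]
(Theorem~\ref{thm:LY}).
The reason is that $|\E e^{zX}|^2$ is an expectation over two samples, which the coins turn into an average of products of positive cosines.
It follows that every cumulant of $X$ of order at least two is bounded by a constant times the variance $\sigma^2$ (Theorem~\ref{thm:cumulants}).

Third, we prove the central limit theorem.
If $\Phi$ is the standard normal distribution function, then
\[
  \sup_{t\in\R}\,\bigl|\P(X-\E X\leq t\sigma)-\Phi(t)\bigr|\leq\frac{C\ell r}{\sigma}
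\]
for a universal constant $C$ (Theorem~\ref{thm:BE}).
The order $1/\sigma$ is optimal.
Heights at several points are jointly Gaussian in the limit (Corollary~\ref{cor:joint}).
We also obtain the probability of each individual value of a height, with relative error $O(\ell r/\sigma)$ in the bulk, and with an estimate which remains valid up to deviations of order $\sigma^2/\ell r$ (Theorem~\ref{thm:local}).

Finally, we pass to infinite volume.
The limit theorems hold in every extremal rough gradient Gibbs measure with integer heights.
By a theorem of Sheffield, they therefore hold on $\Z^2$ at every interior slope outside $\Z^2$ (Corollary~\ref{cor:slope}).

We do not prove convergence to the Gaussian free field, which concerns statistics of bounded variance.
Nor do we treat unbounded increments, as in the solid-on-solid model; see Subsection~\ref{subsec:hyp}.

\subsection{Structure of the article}
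The models are defined in Section~\ref{sec:model}.
Section~\ref{sec:swap} builds the tree and its coins, and Section~\ref{sec:LY} derives the Lee--Yang theorem.
The central limit theorem is proved in Section~\ref{sec:CLT} and refined in Section~\ref{sec:local}.
Section~\ref{sec:gibbs} treats infinite volume.
Throughout, $c$, $C$, and the constants implicit in $O(\cdot)$ are universal, and $c$ and $C$ may change from line to line.

\section{Random height functions}
\label{sec:model}

\subsection{Definition}
Fix integers $\ell\geq3$ and $r\geq1$, and write
\[
  L:=\ell r.
\]
A cycle is called \emph{short} if it has at most $\ell$ edges.
A graph is \emph{$\ell$-simply connected} if it is connected and if every cycle, viewed as a set of edges, is a sum modulo two of finitely many short cycles.
Multiple edges are allowed, but loops are not.

Let $G=(\VV,\EE)$ be a finite $\ell$-simply connected graph with a root $o\in\VV$.
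Orient its edges arbitrarily, and write $\nabla_ef:=f(v)-f(u)$ for $e=uv$.
Let $\HH$ be either $\Z$ with the counting measure, or $\R$ with the Lebesgue measure.

\begin{definition}
\label{def:model}
A \emph{potential of range $r$} is a lower semicontinuous convex function $V:\R\to\R\cup\{\infty\}$ which is infinite outside some compact interval of length $r$.
An \emph{$(\ell,r)$-model} is a probability measure on $\{f\in\HH^\VV:f(o)=0\}$ of the form
\[
  \P(df)=\frac1Z\exp\Bigl(-\sum_{e\in\EE}V_e(\nabla_ef)\Bigr)\prod_{v\neq o}df(v),
\]
where each $V_e$ is a potential of range $r$, and where $Z>0$.
\end{definition}

A convex function on $\Z$ is extended to $\R$ by linear interpolation.
Since $G$ is connected, all heights are bounded random variables.
The position of the root does not matter: for any vertex $y$, the function $f-f(y)$ follows the same model rooted at $y$.

For $a\in\R^\VV$, write $\langle a,f\rangle:=\sum_va_vf(v)$ and
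\[
  \|a\|:=\max\Bigl\{\sum_{v}a_v^+,\sum_{v}a_v^-\Bigr\}.
\]
The variables $f(x)$ and $f(x)-f(y)$, and their averages over $x$ and $y$, are of the form $\langle a,f\rangle$ with $\|a\|\leq1$.

\begin{lemma}
\label{lem:tilt}
If $\P$ is an $(\ell,r)$-model and $\lambda\in\R^\VV$, then the probability measure proportional to $e^{\langle\lambda,f\rangle}\P(df)$ is an $(\ell,r)$-model.
\end{lemma}

\begin{proof}
Each height is a signed sum of increments along a path from $o$.
Therefore $\langle\lambda,f\rangle=\sum_eb_e\nabla_ef$ for some $b\in\R^\EE$.
The function $t\mapsto V_e(t)-b_et$ is a potential of range $r$.
\end{proof}

\subsection{Fixed boundary conditions}
Let $\G$ be a locally finite $\ell$-simply connected graph with a potential of range $r$ on each edge.
A \emph{region} is a finite set of vertices whose complement is nonempty and connected.

\begin{lemma}
\label{lem:fbc}
Fix the heights outside a region $\Lambda$, in such a way that the partition function in $\Lambda$ is positive.
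Then the heights in $\Lambda$ follow an $(\ell,r)$-model.
\end{lemma}

\begin{proof}
Contract the complement of $\Lambda$ to a root $o$ and delete the loops.
The boundary values are absorbed by translating the potentials on the edges at $o$.
It remains to show that the resulting graph $G$ is $\ell$-simply connected.
Since the complement of $\Lambda$ is connected, each cycle of $G$ is the image of a cycle of $\G$.
It is therefore a sum of images of short cycles of $\G$.
Each such image has even degrees and at most $\ell$ edges, so it is a sum of short cycles of $G$.
\end{proof}

\subsection{Examples}
The triangular, square, and hexagonal lattices are $\ell$-simply connected for $\ell=3$, $4$, and $6$ respectively.
The following models fit Definition~\ref{def:model}.
\begin{enumerate}
\item Uniform $K$-Lipschitz functions, integer or real, have $r=2K$.
\item Integer $1$-Lipschitz functions with weight $x\leq1$ per nonzero increment have $r=2$.
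On the triangular lattice, this is the loop $O(2)$ model.
\item If $h$ is a uniform graph homomorphism to $\Z$ and $h_0$ is a fixed one of the same parity, then $(h-h_0)/2$ has $r=1$.
The model of~\cite{LAMMERS} is rescaled in the same way, with $d+1$ in place of $2$, and it has $\ell=d+1$.
\item The six-vertex model with weights $\mathsf a,\mathsf b\leq\mathsf c$ is obtained from the previous example on $\Z^2$, with $h_0$ taking values in $\{0,1\}$.
One adds the two diagonals of each face, with the potentials $|t|\log(\mathsf c/\mathsf a)$ and $|t|\log(\mathsf c/\mathsf b)$ on $[-1,1]$.
\end{enumerate}

\section{The cluster boundary swap}
\label{sec:swap}

In this section, $f$ and $f'$ are independent samples from an $(\ell,r)$-model.
Write $s:=f+f'$ and $g:=f-f'$.
We condition on more and more information, until only the coins are left.

\subsection{Reduction to a uniform measure}
If $\HH=\Z$, then $(f,f')\mapsto(s,g)$ is a bijection onto the pairs of integer functions which vanish at $o$ and agree modulo two.
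If $\HH=\R$, then it is a linear isomorphism.
In both cases, the density of $(s,g)$ is proportional to $\prod_ew_e(\nabla_eg)$, where
\[
  w_e(t):=\exp\Bigl(-V_e\Bigl(\frac{\nabla_es+t}2\Bigr)-V_e\Bigl(\frac{\nabla_es-t}2\Bigr)\Bigr).
\]
The function $w_e$ is even, log-concave, and upper semicontinuous.
It vanishes for $|t|>r$, because the two arguments of $V_e$ differ by $t$.

Given $(s,g)$, sample $\eta_e$ uniformly from $(0,w_e(\nabla_eg)]$, independently for each edge.
The set $\{t:w_e(t)\geq\eta_e\}$ is an interval $[-\rho_e,\rho_e]$ with $0\leq\rho_e\leq r$.
Note that $\rho_e$ is a function of $(s,\eta)$.

\begin{lemma}
\label{lem:uniform}
Conditional on $(s,\eta)$, the function $g$ is uniformly distributed in the set $\Gamma$ of functions in $\HH^\VV$ such that
\begin{enumerate}
\item $g(o)=0$,
\item $|\nabla_eg|\leq\rho_e$ for every edge $e$,
\item $g\equiv s$ modulo two, in the case $\HH=\Z$.
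\end{enumerate}
\end{lemma}

\begin{proof}
The triple $(s,g,\eta)$ has constant density on the set where $0<\eta_e\leq w_e(\nabla_eg)$ for all $e$.
The section of this set at $(s,\eta)$ is $\Gamma$.
\end{proof}

\subsection{Folding the difference}
A \emph{cell} is an interval $[kL,(k+1)L]$ with $k\in\Z$.
Each cell has one \emph{even} endpoint in $2L\Z$ and one \emph{odd} endpoint in $L+2L\Z$.
Assign to each vertex $v$ a cell which contains $g(v)$, using an independent fair coin if there are two.
Write $A(v)$ and $B(v)$ for its even and odd endpoint, and define
\[
  \phi(v):=|g(v)-A(v)|=\operatorname{dist}(g(v),2L\Z)\in[0,L].
\]
The function $g$ is recovered from $\phi$ and the cells by
\begin{equation}
\label{eq:recover}
  g(v)=\Bigl(1-\frac{\phi(v)}L\Bigr)A(v)+\frac{\phi(v)}LB(v).
\end{equation}
The distance to a set is a $1$-Lipschitz function, so
\begin{equation}
\label{eq:philip}
  |\nabla_e\phi|\leq\rho_e\leq r\qquad\text{for every edge $e$.}
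\end{equation}

\begin{definition}
Let $\mathcal F$ be the $\sigma$-algebra generated by $(s,\eta,\phi)$.
An edge $e=uv$ is called \emph{low} if $\phi(u)+\phi(v)\leq\rho_e$, and \emph{high} if $2L-\phi(u)-\phi(v)\leq\rho_e$.
\end{definition}

The next lemma is the reason for the choice $L=\ell r$.

\begin{lemma}
\label{lem:short}
No edge is both low and high, and no short cycle contains both a low edge and a high edge.
\end{lemma}

\begin{proof}
An edge which is both low and high has $2L\leq2\rho_e\leq2r$, which is false.
A low edge has an endpoint with $\phi\leq r/2$, and a high edge has an endpoint with $\phi\geq L-r/2$.
If these two vertices lie on a short cycle, then they are at distance at most $\ell/2$.
Now~\eqref{eq:philip} gives $\ell r-r\leq\ell r/2$, which contradicts $\ell\geq3$.
\end{proof}

\begin{lemma}
\label{lem:cells}
Conditional on $\mathcal F$, the pair $(A,B)$ is uniformly distributed among the assignments of cells such that
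\begin{enumerate}
\item $A(o)=0$,
\item $A$ is constant on every edge which is not high,
\item $B$ is constant on every edge which is not low.
\end{enumerate}
\end{lemma}

\begin{proof}
Condition on $(s,\eta)$.
Given $\phi$, call an assignment of cells \emph{admissible} if~\eqref{eq:recover} defines an element of $\Gamma$.
If $\HH=\Z$, then each pair consisting of $\phi$ and an admissible assignment has probability $2^{-n}/|\Gamma|$, where $n$ is the number of vertices with $\phi(v)\in\{0,L\}$.
This number does not depend on the assignment.
If $\HH=\R$, then for each assignment the map $\phi\mapsto g$ preserves the Lebesgue measure, and almost surely a coin is used only at the root.
In both cases the assignment is, given $\phi$, uniform among the admissible ones.

It remains to identify the admissible assignments.
Since $\phi(o)=0$, we have $g(o)=0$ if and only if $A(o)=0$.
If $\HH=\Z$, then $g(v)=A(v)\pm\phi(v)\equiv\phi(v)$ modulo two for any choice of cells, so the parity condition always holds.
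For an edge $e=uv$, there are four cases.
\begin{enumerate}
\item[(a)] The two cells are equal. Then $|\nabla_eg|=|\nabla_e\phi|\leq\rho_e$ by~\eqref{eq:philip}.
\item[(b)] They share only their even endpoint. Then $|\nabla_eg|=\phi(u)+\phi(v)$, which is at most $\rho_e$ exactly when $e$ is low.
\item[(c)] They share only their odd endpoint. Then $|\nabla_eg|=2L-\phi(u)-\phi(v)$, which is at most $\rho_e$ exactly when $e$ is high.
\item[(d)] They are disjoint. Then $|\nabla_eg|\geq L>\rho_e$.
\end{enumerate}
As $e$ is not both low and high, the constraint $|\nabla_eg|\leq\rho_e$ is equivalent to conditions (2) and (3) at $e$.
\end{proof}

\subsection{The level set decomposition}

\begin{definition}
An \emph{even level set} is the vertex set of a connected component of $G$ with the high edges removed.
An \emph{odd level set} is the vertex set of a connected component of $G$ with the low edges removed.
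A \emph{boundary} is a nonempty intersection $F=\alpha\cap\beta$ of an even level set $\alpha$ and an odd level set $\beta$.
The \emph{level set decomposition} $\LSD$ is the bipartite graph with one vertex for each even level set and one for each odd level set, in which each boundary $\alpha\cap\beta$ is an edge from $\alpha$ to $\beta$.
\end{definition}

The names are taken from~\cite{LAMMERS}, although a boundary is now a set of vertices rather than a set of edges.
The boundaries partition $\VV$, and the graph $\LSD$ is $\mathcal F$-measurable.

\begin{lemma}
\label{lem:tree}
The graph $\LSD$ is a tree.
\end{lemma}

\begin{proof}
No edge of $G$ is both low and high, so neighbours in $G$ share a level set.
Hence $\LSD$ is connected.
Fix a boundary $F$; we show that it lies on no cycle of $\LSD$.

Say that an edge of $G$ \emph{leaves} $F$ if exactly one of its endpoints is in $F$.
Such an edge is low or high, since otherwise its endpoints would share both level sets.
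Let $D$ be the set of low edges which leave $F$.
We claim that each short cycle has an even number of edges in $D$.
This is clear if the cycle has no low edge.
Otherwise it has no high edge, by Lemma~\ref{lem:short}.
Its edges in $D$ are then exactly its edges which leave $F$, and their number is even.

Since $G$ is $\ell$-simply connected, every cycle has an even number of edges in $D$.
Thus there is a function $\chi:\VV\to\Z/2\Z$ which changes value exactly across the edges in $D$.
It is constant on each odd level set, because all edges in $D$ are low.
An edge which is not high belongs to $D$ if and only if it leaves $F$.
Therefore $\chi+1_F$ is constant on each even level set.

Label each odd level set with its value of $\chi$, and each even level set with its value of $\chi+1_F$.
If $F'$ is a boundary and $v\in F'$, then the labels at the two ends of $F'$ differ by $1_F(v)$.
So $F$ is the only edge of $\LSD$ across which the label changes, and no cycle can contain it.
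\end{proof}

\subsection{The coins}

\begin{theorem}
\label{thm:swap}
There are $\mathcal F$-measurable functions $\psi_F:\VV\to[0,L]$ and signs $\varepsilon_F\in\{\pm1\}$, indexed by the boundaries, such that
\[
  f-f'=\sum_F\varepsilon_F\psi_F.
\]
Conditional on $\mathcal F$, the signs are independent and uniformly distributed.
The sum $f+f'$ is $\mathcal F$-measurable.
\end{theorem}

\begin{proof}
Root the tree $\LSD$ at the even level set containing $o$.
By Lemma~\ref{lem:cells}, the function $A$ is constant on even level sets and $B$ is constant on odd level sets.
Together they define a function $h$ on the vertices of $\LSD$ which vanishes at the root and changes by $\pm L$ across each edge.
Conversely, any such $h$ takes values in $2L\Z$ on even level sets and in $L+2L\Z$ on odd ones, so it defines an assignment of cells as in Lemma~\ref{lem:cells}.
Hence $h$ is, conditional on $\mathcal F$, uniform among these functions.

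Let $L\varepsilon_F$ be the increment of $h$ across $F$, in the direction away from the root.
By Lemma~\ref{lem:tree}, each choice of signs occurs for exactly one $h$, so the signs are conditionally independent and uniform.
For any level set $\gamma$, the value $h(\gamma)$ is the sum of $L\varepsilon_F$ over the boundaries $F$ on the path from the root to $\gamma$.
By~\eqref{eq:recover}, the value $g(v)$ is a convex combination of two such sums, with $\mathcal F$-measurable weights.
Let $\psi_F(v)$ be the coefficient of $\varepsilon_F$ in this combination.
\end{proof}

\begin{remark}
Theorem~\ref{thm:swap} gives $\Cov(f(x),f(y))=\frac12\E\sum_F\psi_F(x)\psi_F(y)$, which is the analogue of the covariance identity in~\cite{LAMMERS}.
\end{remark}

\section{The Lee--Yang theorem}
\label{sec:LY}

\subsection{The zero-free strip}

\begin{theorem}
\label{thm:LY}
Let $f$ follow an $(\ell,r)$-model, and let $\lambda,a\in\R^\VV$ with $\|a\|\leq1$.
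Then the function
\[
  \theta\mapsto\bigl|\E e^{\langle\lambda+i\theta a,f\rangle}\bigr|
\]
is even, and it is strictly positive and nonincreasing on $[0,\pi/(2L))$.
\end{theorem}

\begin{proof}
Use $f$ for the expectation and $f'$ for its complex conjugate, and then condition on $\mathcal F$.
Theorem~\ref{thm:swap} yields
\[
  \bigl|\E e^{\langle\lambda+i\theta a,f\rangle}\bigr|^2
  =\E\bigl[e^{\langle\lambda,f+f'\rangle}e^{i\theta\langle a,f-f'\rangle}\bigr]
  =\E\Bigl[e^{\langle\lambda,f+f'\rangle}\prod_F\cos\bigl(\theta\langle a,\psi_F\rangle\bigr)\Bigr].
\]
Since $0\leq\psi_F\leq L$, we have $|\langle a,\psi_F\rangle|\leq L\|a\|\leq L$.
Each cosine is therefore even in $\theta$, and positive and nonincreasing on $[0,\pi/(2L))$.
\end{proof}

\subsection{The cumulants}
It is well understood that zero-free regions lead to normal approximation; see~\cite{LPRS}, and~\cite{MS} for sharp general results.
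The monotonicity in Theorem~\ref{thm:LY} allows for a short direct argument.
It is the classical estimate for the coefficients of a typically real function~\cite{ROGOSINSKI}.

\begin{theorem}
\label{thm:cumulants}
Let $f$ follow an $(\ell,r)$-model, and let $X=\langle a,f\rangle$ with $\|a\|\leq1$.
Then the cumulants of $X$ satisfy
\[
  |\kappa_m(X)|\leq m!\,L^{m-2}\Var X\qquad\text{for every $m\geq2$.}
\]
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:LY}, the function $K(z):=\log\E e^{zX}$ extends analytically from $\R$ to the strip $|\operatorname{Im}z|<\pi/(2L)$.
For $x\in\R$ and $0<\theta<\pi/(2L)$, the same theorem gives
\[
  \operatorname{Im}K'(x+i\theta)=-\frac{\partial}{\partial\theta}\operatorname{Re}K(x+i\theta)\geq0.
\]
The strip contains the closed disc of radius $1/L$ around zero.
On its boundary,
\[
  \operatorname{Im}K'(e^{it}/L)=\sum_{n\geq1}c_n\sin nt,\qquad\text{where}\quad c_n:=\frac{\kappa_{n+1}(X)}{n!\,L^n}.
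\]
Therefore
\[
  c_n=\frac2\pi\int_0^\pi\operatorname{Im}K'(e^{it}/L)\,\sin nt\,dt.
\]
The first factor in the integrand is nonnegative, and $|\sin nt|\leq n\sin t$ on $[0,\pi]$.
Hence $|c_n|\leq nc_1$, that is, $|\kappa_{n+1}(X)|\leq n\cdot n!\,L^{n-1}\Var X$.
\end{proof}

\section{The central limit theorem}
\label{sec:CLT}

In this section and the next, $f$ follows an $(\ell,r)$-model, and $X=\langle a,f\rangle$ with $\|a\|\leq1$ and $\sigma^2:=\Var X>0$.
Write
\[
  Y:=\frac{X-\E X}\sigma,\qquad\Delta:=\frac\sigma L=\frac{\sigma}{\ell r},\qquad H(z):=\log\E e^{zY}.
\]
Theorem~\ref{thm:cumulants} says that
\begin{equation}
\label{eq:series}
  H(z)=\frac{z^2}2+\sum_{m\geq3}b_mz^m\qquad\text{with}\quad|b_m|\leq\Delta^{2-m},
\end{equation}
for $|z|<\Delta$.

\subsection{The rate of convergence}

\begin{theorem}
\label{thm:BE}
We have $\sup_{t\in\R}|\P(Y\leq t)-\Phi(t)|\leq C\ell r/\sigma$.
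\end{theorem}

\begin{proof}
For real $t$ with $|t|\leq\Delta/5$, we find from~\eqref{eq:series} that
\[
  \Bigl|H(it)+\frac{t^2}2\Bigr|\leq\frac{|t|^3}{\Delta-|t|}\leq\frac{5|t|^3}{4\Delta}\leq\frac{t^2}4.
\]
Since $|e^w-1|\leq|w|e^{|w|}$, this implies
\begin{equation}
\label{eq:cf}
  \bigl|\E e^{itY}-e^{-t^2/2}\bigr|\leq\frac{5|t|^3}{4\Delta}e^{-t^2/4}\qquad\text{for $|t|\leq\Delta/5$.}
\end{equation}
Esseen's smoothing inequality~\cite[Section~XVI.3]{FELLER} states that, for any $T>0$,
\[
  \sup_t|\P(Y\leq t)-\Phi(t)|\leq\frac1\pi\int_{-T}^T\frac{|\E e^{itY}-e^{-t^2/2}|}{|t|}\,dt+\frac CT.
\]
Take $T=\Delta/5$ and insert~\eqref{eq:cf}.
\end{proof}

\begin{corollary}
\label{cor:joint}
Let $f_n$ follow an $(\ell,r)$-model for each $n$, with $\ell$ and $r$ fixed.
Let $X_n\in\R^k$ have coordinates $\langle a_n^j,f_n\rangle$ with $\|a_n^j\|\leq1$.
Suppose that $\sigma_n\to\infty$ and that the covariance matrix of $X_n/\sigma_n$ converges to $\Sigma$.
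Then $(X_n-\E X_n)/\sigma_n$ converges in law to the centred Gaussian vector with covariance $\Sigma$.
\end{corollary}

\begin{proof}
Fix $u\in\R^k$ with $\sum_j|u_j|\leq1$, so that $\|\sum_ju_ja_n^j\|\leq1$.
The variance of $\langle u,X_n\rangle/\sigma_n$ tends to $\langle u,\Sigma u\rangle$.
By Theorem~\ref{thm:cumulants}, its cumulants of order $m\geq3$ tend to zero.
Conclude with the method of moments and the Cram\'er--Wold theorem.
\end{proof}

\subsection{The role of the hypotheses}
\label{subsec:hyp}
The order $1/\sigma$ in Theorem~\ref{thm:BE} cannot be improved.
Indeed, by Chebyshev's inequality, an integer variable with variance $\sigma^2\geq1$ has an atom of mass at least $c/\sigma$.

Convexity alone is not enough for a statement which is uniform in the boundary values.
In the solid-on-solid model $V(t)=|t|$, a vertex with two neighbours at height $0$ and two at height $N$ is uniform on $\{0,\dots,N\}$, up to an event of probability $O(1/N)$.
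We do not know whether the dependence on $\ell$ can be removed.

\section{The local limit theorem}
\label{sec:local}

If $X=f(x)-f(y)$, then write $p$ for the mass function of $X$ when $\HH=\Z$, and for its density when $\HH=\R$.
The choice $y=o$ gives $X=f(x)$.

\begin{theorem}
\label{thm:local}
There are universal constants $c_0,C_0>0$ such that the following hold whenever $\Delta\geq C_0$.
\begin{enumerate}
\item For $0\leq t\leq c_0\Delta$,
\[
  \P(Y\geq t)=(1-\Phi(t))\exp\Bigl(O\Bigl(\frac{1+t^3}\Delta\Bigr)\Bigr).
\]
\item Suppose that $X=f(x)-f(y)$. Let $k\in\HH$ and $t:=(k-\E X)/\sigma$. If $|t|\leq c_0\Delta$, then
\[
  p(k)=\frac1{\sqrt{2\pi}\,\sigma}\exp\Bigl(-\frac{t^2}2+O\Bigl(\frac{1+|t|^3}\Delta\Bigr)\Bigr).
\]
\end{enumerate}
\end{theorem}

We first prove the second statement at $t=0$, using log-concavity.
The general case then follows from Cram\'er's method of tilting.

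\subsection{Log-concavity}
The following lemma is due to Sheffield~\cite[Chapter~8]{SHEFFIELD}.
We include a proof, which is short in the present setting.

\begin{lemma}
\label{lem:logconcave}
If $X=f(x)-f(y)$, then $p$ is log-concave and its support is an interval of $\HH$.
\end{lemma}

\begin{proof}
Move the root to $y$, so that $X=f(x)$.
If $\HH=\R$, then this is Pr\'ekopa's theorem~\cite{PREKOPA} that marginals of a log-concave density are log-concave.
We always take this version of $p$.

Let $\HH=\Z$, condition on $(s,\eta)$, and let $g\in\Gamma$ satisfy $g(x)=m\geq2$.
Call an edge $e=uv$ \emph{tight} if $|g(u)-1|+|g(v)-1|>\rho_e$.
The values of $g$ at the endpoints of a tight edge lie strictly on the same side of $1$, since otherwise this sum would equal $|\nabla_eg|$.
The cluster of $x$ formed by the tight edges therefore does not contain the root.
Replace $g$ by $2-g$ on this cluster.
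The edges which leave the cluster are not tight, so the result is in $\Gamma$.
The operation preserves $|g-1|$, and hence the cluster, so it is injective.

Lemma~\ref{lem:uniform} now gives $\P(g(x)=m\,|\,s)\leq\P(g(x)=2-m\,|\,s)$.
Take $m=j-k$ and integrate over the event $s(x)=j+k$, to obtain
\[
  p(j)p(k)\leq p(j-1)p(k+1)\qquad\text{whenever $j\geq k+2$.}
\]
Both assertions follow.
\end{proof}

\subsection{The value at the mean}

\begin{lemma}
\label{lem:centre}
Let $X=f(x)-f(y)$, and suppose that $k:=\E X$ belongs to $\HH$.
If $\Delta$ exceeds a universal constant, then
$\sqrt{2\pi}\,\sigma p(k)=1+O(1/\Delta)$.
\end{lemma}

\begin{proof}
We first claim that
\begin{equation}
\label{eq:plip}
  |p(k+j)-p(k)|\leq C|j|/\sigma^2\qquad\text{for every $j\in\HH$.}
\end{equation}
By Theorem~\ref{thm:BE}, the intervals $[k-2\sigma,k-\sigma]$ and $[k+\sigma,k+2\sigma]$ both have probability at least $1/10$.
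They therefore contain points $k_-$ and $k_+$ at which $p\geq c_1/\sigma$, where $c_1:=1/20$.
By Lemma~\ref{lem:logconcave}, we have $p\geq c_1/\sigma$ on $[k-\sigma,k+\sigma]\cap\HH$.

Now let $m$ be any point with $p(m)\geq c_1/\sigma$.
One of $k_\pm$ is at distance at least $\sigma$ from $m$.
On the half of the segment from $m$ to this point which is nearest to $m$, log-concavity gives $p\geq(c_1p(m)/\sigma)^{1/2}$.
This half has measure at least $\sigma/2$ in $\HH$, so $p(m)\leq4/(c_1\sigma)$.
Thus $p\leq C/\sigma$ everywhere, which proves~\eqref{eq:plip} for $|j|>\sigma/2$.
Moreover, the concave function $\log p$ oscillates by at most $C$ on $[k-\sigma,k+\sigma]$.
It is therefore $(C/\sigma)$-Lipschitz on $[k-\sigma/2,k+\sigma/2]$, and the claim follows.

Let $J$ be the probability density on $\R$ proportional to $(\sin(t/4)/t)^4$.
Its Fourier transform $\hat J$ is supported in $[-1,1]$, and satisfies $|\hat J|\leq1$ and $|\hat J(u)-1|\leq C|u|$.
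Put $J_L(t):=J(t/(5L))/(5L)$.
The integral of $J_L$ over $\HH$ equals one; for $\HH=\Z$ this follows from the Poisson summation formula.
The integral of $|j|J_L(j)$ over $\HH$ is at most $CL$.
Hence~\eqref{eq:plip} implies that
\[
  \E J_L(X-k)=p(k)+O(L/\sigma^2).
\]
On the other hand, Fourier inversion and~\eqref{eq:cf} give
\[
  \E J_L(X-k)=\frac1{2\pi\sigma}\int_{-\Delta/5}^{\Delta/5}\hat J(5t/\Delta)\,\E e^{itY}\,dt
  =\frac1{2\pi\sigma}\Bigl(\int_\R e^{-t^2/2}\,dt+O(1/\Delta)\Bigr).
\]
Compare the last two displays.
\end{proof}

\subsection{Tilting}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
By~\eqref{eq:series}, we have for real $|h|\leq\Delta/5$,
\[
  H(h)=h^2/2+O(|h|^3/\Delta),\qquad H'(h)=h+O(h^2/\Delta),\qquad H''(h)=1+O(|h|/\Delta).
\]
Let $|t|\leq c_0\Delta$.
If $c_0$ is small enough, then $H'(h)=t$ has a solution $h$ of the same sign as $t$ with $|h|\leq2|t|$.
Write $v:=H''(h)^{1/2}$.
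Then
\begin{equation}
\label{eq:tilt}
  h=t+O(t^2/\Delta),\qquad v=1+O(|t|/\Delta),\qquad H(h)-ht=-t^2/2+O(|t|^3/\Delta),
\end{equation}
and we may assume that $\frac12\leq v\leq2$.
Define $\P_h:=e^{hY-H(h)}\P$.
This is an $(\ell,r)$-model by Lemma~\ref{lem:tilt}, and in this model $Y$ has mean $t$ and variance $v^2$.

Start with the second statement.
Under $\P_h$, the variable $X$ has mean $k$ and variance $v^2\sigma^2$.
Write $p_h$ for its mass function or density.
By Lemma~\ref{lem:centre},
\[
  p(k)=e^{H(h)-ht}p_h(k)=e^{H(h)-ht}\,\frac{1+O(1/\Delta)}{\sqrt{2\pi}\,v\sigma}.
\]
Now insert~\eqref{eq:tilt}.

For the first statement, write $W:=(Y-t)/v$, so that
\[
  \P(Y\geq t)=e^{H(h)-ht}\,\E_h\bigl[e^{-hvW}1_{\{W\geq0\}}\bigr].
\]
For $u\geq0$, define $R(u):=\int_0^\infty e^{-uw}\,d\Phi(w)=e^{u^2/2}(1-\Phi(u))$.
Then $R(u)\geq c/(1+u)$.
Also $|R'|\leq R$, since $-R'/R$ is nonnegative, decreasing, and equal to $\sqrt{2/\pi}$ at zero.
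The function $w\mapsto e^{-hvw}1_{\{w\geq0\}}$ has total variation at most two.
Theorem~\ref{thm:BE} for $\P_h$ therefore shows that the last expectation equals
\[
  R(hv)+O(1/\Delta)=R(hv)\Bigl(1+O\Bigl(\frac{1+t}\Delta\Bigr)\Bigr)=R(t)\exp\Bigl(O\Bigl(\frac{1+t^2}\Delta\Bigr)\Bigr).
\]
In the final step we used that $hv=t+O(t^2/\Delta)$, and that $(1+t)/\Delta\leq1/C_0+c_0$ is small.
Insert~\eqref{eq:tilt} once more to finish the proof.
\end{proof}

\section{Gradient Gibbs measures}
\label{sec:gibbs}

\subsection{Definition}
In this section $\HH=\Z$.
Let $\G$ be an infinite, locally finite, $\ell$-simply connected graph which is the union of an increasing sequence of regions $\Lambda_n$.
Put a potential of range $r$ on each edge.

A \emph{gradient measure} is a probability measure on integer functions on $\G$ modulo additive constants, under which every edge has finite energy almost surely.
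For finite $\Lambda$, let $\mathcal T_\Lambda$ be the $\sigma$-algebra generated by the height differences between vertices outside $\Lambda$.
A gradient measure is a \emph{gradient Gibbs measure} if, for each finite $\Lambda$, its conditional law given $\mathcal T_\Lambda$ is the model in $\Lambda$ with the corresponding boundary values.
It is \emph{extremal} if it is trivial on $\bigcap_\Lambda\mathcal T_\Lambda$.
Following~\cite{SHEFFIELD}, we call it \emph{rough} if it is not the image of a Gibbs measure on the functions themselves.

\subsection{Rough phases}

\begin{theorem}
\label{thm:gibbs}
Let $\mu$ be an extremal gradient Gibbs measure.
Then Theorems~\ref{thm:cumulants}, \ref{thm:BE}, and~\ref{thm:local} hold for $X=f(x)-f(y)$ under $\mu$.
If $\mu$ is also rough, then $\Var_\mu X\to\infty$ as $x\to\infty$ with $y$ fixed, and consequently $X$ is asymptotically normal.
\end{theorem}

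\begin{proof}
The variable $X$ takes finitely many values.
By the backward martingale theorem and extremality, its conditional law given $\mathcal T_{\Lambda_n}$ converges almost surely to its law under $\mu$.
The same is then true for its mean, variance, and cumulants.
By Lemma~\ref{lem:fbc}, the three theorems apply to each conditional law once $x,y\in\Lambda_n$.
They pass to the limit, after adjusting the universal constants.

Suppose that $\Var_\mu(f(x_n)-f(y))$ stays bounded along a sequence $x_n\to\infty$.
Let $m_n$ be an integer nearest to the mean of $f(x_n)-f(y)$, and define $f_n:=f-f(x_n)+m_n$.
The variables $f_n(y)$ are tight, and the increment on each edge is bounded.
A subsequence of $f_n$ therefore converges in law, in the product topology.
If $x_n\notin\Lambda$, then the values of $f_n$ outside $\Lambda$ generate $\mathcal T_\Lambda$, so $f_n$ satisfies the Dobrushin--Lanford--Ruelle equation in $\Lambda$.
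These equations are local and pass to the limit.
The limit is thus a Gibbs measure with image $\mu$, which means that $\mu$ is not rough.
\end{proof}

\subsection{The square lattice}
Let $\G=\Z^2$, with a potential $V_1$ on the horizontal edges and a potential $V_2$ on the vertical edges.
Suppose that $V_i$ is convex, and finite exactly on a nondegenerate compact interval $I_i$ with integer endpoints.
We quote the following from~\cite[Chapter~9]{SHEFFIELD}.
For each $u$ in the interior of $I_1\times I_2$, there is a unique ergodic gradient Gibbs measure $\mu_u$ of slope $u$ with minimal specific free energy.
This measure is extremal, and it is rough if $u\notin\Z^2$.
Theorem~\ref{thm:gibbs} now gives our last result.

\begin{corollary}
\label{cor:slope}
Let $u\notin\Z^2$ lie in the interior of $I_1\times I_2$, and write $\sigma(x)^2$ for the variance of $f(x)-f(0)$ under $\mu_u$.
Then $\sigma(x)\to\infty$ as $|x|\to\infty$, and
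\[
  \frac{f(x)-f(0)-\langle u,x\rangle}{\sigma(x)}
\]
converges in law to the standard normal distribution.
The Kolmogorov distance to the limit is at most $Cr/\sigma(x)$, and the estimates of Theorem~\ref{thm:local} hold for large $|x|$.
\end{corollary}

\end{document}
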